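\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\del}{\partial}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\HFh}{\widehat{HF}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\yh}{\widehat{y}}

\begin{document}

\title{End Floer homology over the integers and exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 57R58; Secondary 57R55, 57R17}

\begin{abstract}
For every non-zero subgroup $A$ of $\Q$ we construct an exotic $\R^4$ whose End Floer homology, modulo torsion, is a direct sum of infinitely many copies of $A$. In particular, the set of primes modulo which End Floer homology detects an exotic $\R^4$ can be prescribed arbitrarily.
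\end{abstract}

\maketitle

\section{Introduction}

In this paper we compute, over the integers and up to torsion, the End Floer homology of an uncountable family of exotic $\R^4$'s. We find that every subgroup of $\Q$ appears.

We recall Gadgil's definition~\cite{Ga}. Let $X$ be homeomorphic to $\R^4$ and let $K_1\subset K_2\subset\dots$ be an exhaustion of $X$ by compact submanifolds with connected boundaries $M_i$. It is \emph{admissible} if $H^1(K_j-\operatorname{int}K_i)\to H^1(M_j)$ is onto whenever $i<j$. The reduced Heegaard Floer groups of the $M_i$, in the $Spin^c$ structures inherited from $X$, then form a directed system. Its limit $HE(X)$ is the \emph{End Floer homology}. It does not depend on the admissible exhaustion, and it vanishes for $\R^4$. Coefficients are in $\Z$ unless indicated.

The main theorem of~\cite{Ga} is that a twisted version of $HE(X)$ is non-zero for some $X$. Eli, Hom and Lidman~\cite{EHL} gave $HE(X;\Z/2)$ an absolute grading and used it to distinguish a countably infinite family of exotic $\R^4$'s. Their method is developed further in~\cite{EW,El}. Uncountable families go back to Taubes~\cite{Ta} and, inside $\R^4$, to DeMichelis and Freedman~\cite{DF}, who used gauge theory on periodic ends.

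Our main result concerns $HE(X)$ as an abstract group. We write $G^{\infty}$ for the direct sum of countably infinitely many copies of $G$.

\begin{theorem}\label{main}
For every subgroup $A$ of $\Q$ there is an open subset $X_A$ of $\R^4$, homeomorphic to $\R^4$ and having an admissible exhaustion, such that
\begin{enumerate}
\item $HE(X_A)/\Tors\cong A^{\infty}$, and
\item $HE(X_A;\F)\cong (A\otimes\F)^{\infty}$ for every field $\F$.
\end{enumerate}
\end{theorem}

Any $A\neq0$ gives the main theorem of~\cite{Ga}, with the twisting form equal to zero. As $A^\infty$ determines $A$, the group $HE(X)$ takes continuum many isomorphism types. Taking $A=\Z[1/p:p\notin\mathcal P]$ gives the following.

\begin{corollary}
For every set $\mathcal P$ of primes there is an exotic $\R^4$, $X$, such that $HE(X;\Q)\neq0$, and $HE(X;\Z/p)\neq 0$ if and only if $p\in\mathcal P$.
\end{corollary}

For instance, $X_\Q$ is detected over $\Q$ but modulo no prime. We also study end sums of these manifolds.

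\begin{theorem}\label{sums}
\begin{enumerate}
\item Every countable direct sum of subgroups of $\Q$ is a direct summand of $HE(X)/\Tors$ for some $X$ homeomorphic to $\R^4$.
\item There is a family of continuum many of the $X_A$ such that the oriented diffeomorphism type of a finite or countable end sum of its members determines how often each member occurs.
\end{enumerate}
\end{theorem}

These results fall short of a full realisation theorem. We do not determine the torsion of $HE(X_A)$, and we do not know whether every countable torsion-free abelian group occurs in Theorem~\ref{sums}(1).

The idea of the proof is to insert, between the stages of a construction like that of a Casson handle, a piece containing a torus. The $k$-th surgery on this torus multiplies the map on reduced Floer homology by $k$. The piece and the torus come from Gompf's infinite order corks~\cite{Go3}; corks are related to exotic $\R^4$'s in~\cite{Go4}. What we add is an attaching curve which bounds a disc when $k=0$, and along which Floer homology is transmitted without loss when $k=1$.

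\section{Blocks}\label{blocks}

All manifolds are smooth and oriented, all knots are oriented, and embeddings of $4$-manifolds preserve orientation.

\begin{definition}
A \emph{disc exterior} is the exterior $K$ of a properly embedded disc in $B^4$, with the framed meridian $\tau\subset\del K$ along which a $2$-handle restores $B^4$. We call this framing $0$. A \emph{block} is a disc exterior $P$ with a knot $a\subset\del P-\tau$ that is null-homologous in $\del P$ and unknotted in $\del B^4$. Framings of $a$ are measured from the Seifert framing.
\end{definition}

Thus $K$ has the homology of a circle, $\del K$ is $0$-surgery on a slice knot, and $\tau$ normally generates both $\pi_1(K)$ and $\pi_1(\del K)$.

Given a disc exterior $K$ and a block $P$, form $KP$ by identifying neighbourhoods of $\tau\subset\del K$ and $a\subset\del P$, matching the $0$-framings. Let $W(K,P)=(\del K\times[0,1])\cup P$ be the resulting cobordism from $\del K$ to $\del(KP)$. Write $h$ for a $0$-framed $2$-handle along $\tau$. Since $a$ is an unknot in the boundary of the ball $P\cup h$, this ball is a standard $2$-handle with attaching circle $a$. Hence
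\begin{equation}\label{cap}
KP\cup h\cong K\cup h\cong B^4,
\end{equation}
where the first diffeomorphism is the identity on $K$. In particular $KP$ is a disc exterior.

Let $K'$ be $K$ with a $(-1)$-framed $2$-handle along $\tau$. This is a homology ball, whose boundary is $(+1)$-surgery on the slice knot. For a block $P$, let $B(P)$ be $P'$ with a $(+1)$-framed $2$-handle along $a$. Its intersection form is $(+1)$ and its boundary is a homology sphere.

Let $N$ be the nucleus of the $K3$ surface $E(2)$, that is, a regular neighbourhood of a cusp fibre and a section.

\begin{definition}
A block $P$ is \emph{positive} if the disjoint union of $B(P)$ and $N$ embeds in a closed connected symplectic $4$-manifold.
\end{definition}

We obtain positive blocks by cabling. Let $P^c$ be the block obtained from $P$ by replacing $a$ with its $(2,1)$-cable. Let $C(P)$ be $P'$ with a $0$-framed $2$-handle along $a$ and a $(-2)$-framed $2$-handle along a meridian of $a$.

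\begin{lemma}\label{cable}
If the disjoint union of $C(P)$ and $N$ embeds in a closed connected symplectic $4$-manifold, then $P^c$ is positive.
\end{lemma}
\begin{proof}
Slide the meridional handle over the handle along $a$. It becomes a $0$-framed $(1,1)$-curve around $a$, so the two attaching circles form the closure of the braid $\sigma_1^2$ in a neighbourhood of $a$. Slide again, using a band that resolves one crossing. The handle is now attached along the closure of $\sigma_1$, which is the $(2,1)$-cable, with framing $0+0+2=2$. Blowing up a point of its core lowers the framing to $1$. So $B(P^c)$ embeds in a blow-up of $C(P)$, and a blow-up of a symplectic manifold is symplectic.
\end{proof}

Let $\Sigma$ be the torus $T^2$ minus an open disc, and let $\alpha,\beta\subset\Sigma$ be the two coordinate circles.

\begin{lemma}\label{J}
There is a positive block $J$ such that $\pi_1(J)=\Z$ and $\del J-a$ contains a torus meeting $\tau$ transversely in one point.
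\end{lemma}
\begin{proof}
Fix distinct points $u,v\in\del D^2$. Let $P$ be $\Sigma\times D^2$ with a $2$-handle along $\alpha\times u$, framed $-1$ relative to the product framing. Set $a=\del\Sigma\times0$ and $\tau=\beta\times v$, with the product framings. The handles along $\alpha\times u$ and $\tau$ cancel the two $1$-handles of $\Sigma\times D^2$. So $P\cong S^1\times B^3$ is a disc exterior. The knot $a$ bounds a copy of $\Sigma$ in $\del P$, and surgery on $\tau$ compresses $\Sigma\times v$ to a disc. So $P$ is a block. If $\alpha'$ is parallel to $\alpha$, the torus $\alpha'\times\del D^2$ misses $a$ and meets $\tau$ once.

The manifold $C(P)$ is $T^2\times D^2$ with $(-1)$-framed handles along $\alpha$ and $\beta$ and a $(-2)$-framed handle along a circle $*\times\del D^2$. This is $N$; see~\cite[Section~8.2]{GS}. As $E(2)$ contains three disjoint nuclei~\cite{GM}, we can take $J=P^c$.
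\end{proof}

The next lemma is our main construction.

\begin{lemma}\label{H}
There are blocks $H_k$, $k\in\Z$, with the following properties.
\begin{enumerate}
\item The knot $a$ bounds a smooth disc in $H_0$.
\item There is a copy of $T^2\times D^2$ in the interior of $H_0$, with meridian $m$, and a class $\lambda\in H_1(T^2\times\del D^2)$, such that $H_k$ is obtained from $H_0$ by regluing $T^2\times D^2$ with meridian $m+k\lambda$.
\item $H_1$ is positive.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the disc exterior.}
Let $I=[-1,1]$, let $V=I\times\Sigma$ and let $S=\del V$. Orient $\Sigma\times S^1$ as the top face of $V\times S^1$, and fix distinct $\theta_0,\theta_1,\theta_2\in S^1$. Let $Q$ be obtained from $\Sigma\times S^1$ by $(-1)$-surgery on $\alpha\times\theta_1$ and $(+1)$-surgery on $\beta\times\theta_2$, relative to the fibre framings. Then $Q$ is the exterior of the figure-eight knot. Its fibre $\Sigma\times\theta_0$ is a plumbing of two Hopf bands with cores $\alpha$ and $\beta$, and $p\times S^1$ is a meridian for $p\in\del\Sigma$.

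Let $H=I\times Q$ and $\tau=(\frac12,p)\times S^1$, with the product framing. A $3$-dimensional $2$-handle along the meridian turns $Q$ into $B^3$. So $H\cup h=I\times B^3$, and $H$ is a disc exterior. We identify $V$ with $V\times\theta_0\subset H$, so that $S\subset\del H$.

\emph{Step 2: an unknot.}
Let $\zeta\subset\Sigma$ be a properly embedded arc that misses $\beta$ and $p$ and crosses $\alpha$ once. On $S$ consider the curves
$$\alpha_+=1\times\alpha,\qquad \beta_-=(-1)\times\beta,\qquad\delta=\del(I\times\zeta).$$
Let $S_\alpha\subset S$ be a thin regular neighbourhood of $\alpha_+\cup\delta$, and let $\gamma=\del S_\alpha$. The curve $\gamma$ bounds a disc $D\subset V$ that cuts $V$ into two solid tori, with longitudes $\alpha_+$ and $\beta_-$.

We claim that $\gamma$ is unknotted in $\del(I\times B^3)$, which is the double of $B^3$. There, $S$ minus a disc around $(\frac12,p)$ is the union of $\Sigma$ and its mirror image along an arc $\ell\subset\del\Sigma$. The curve $\delta$ is the union of $\zeta$ and its mirror image. Let $\ell_0\subset\ell$ join the ends of $\zeta$. The loop $\zeta\cup\ell_0$ is parallel to $\beta$ in $\Sigma$, so it is an unknot with surface framing $\epsilon=\pm1$. Its mirror image is an unknot with framing $-\epsilon$. Hence the band of $S_\alpha$ lying in the second ball can be isotoped, relative to its ends, to a band along $\ell_0$ with $-\epsilon$ full twists. This turns $S_\alpha$ into the surface obtained from $\Sigma$ by untwisting the band with core $\beta$. The boundary of that surface is unknotted, as claimed.

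\emph{Step 3: twisting.}
Let $g$ be a Dehn twist of $S$ supported in $(-\frac14,\frac14)\times\del\Sigma$. The map $g\times\mathrm{id}$ on $I\times\del\Sigma\times S^1$ extends by the identity to a diffeomorphism $\varphi$ of $\del H$. As $\varphi$ is the identity near $\tau$, it induces a diffeomorphism of $S^3$. So $g^k(\gamma)$ is an unknot. It bounds $g^k(S_\alpha)$, so it is null-homologous in $\del H$ and its $0$-framing is the one given by $S$. Thus $G_k=(H,g^k(\gamma),\tau)$ is a block. We set $H_k=G_k^c$.

Two parallel copies of $D$ joined by a band give~(1). For~(2), we may regard $H_k$ as $H_0$ cut along an inner parallel copy of $\del H$ and reglued by $\varphi^k$. The map $\varphi$ is a twist along the torus $0\times\del\Sigma\times S^1$ in the direction of $\del\Sigma$. This regluing is therefore a surgery as in~(2), with $\lambda=\pm[\del\Sigma]$.

\emph{Step 4: a symplectic manifold.}
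Let $M=V\cup V^*$, where $V^*$ is a mirror copy of $V$ and $x\in\del V^*$ is glued to $g(x)\in S$. This is the open book with page $\Sigma$ and monodromy a boundary twist. Equivalently, it is the circle bundle over $T^2$ of Euler number $\pm1$, with the pages as sections over $\Sigma$. The mirror disc $D^*$ has boundary $g(\gamma)$. It is the cocore of a $1$-handle that joins two solid tori $V_\alpha,V_\beta\subset V^*$, with longitudes $\alpha_+$ and $\beta_-$. Their cores are sections of the fibration $M\to T^2\to S^1$ given by the sum of the coordinates.

By Thurston's construction~\cite{Th}, $M\times S^1$ has a symplectic form for which the products of these cores with $S^1$ are symplectic tori. Replace each of $V_\alpha\times S^1$ and $V_\beta\times S^1$ by the complement of a fibre neighbourhood in $E(2)$. Glue so that the longitude and the $S^1$ factor become the two standard vanishing cycles. The result $\Omega$ is symplectic by~\cite{Go2}. It is a link surgery manifold of Fintushel and Stern~\cite{FS}, associated with the Whitehead link.

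Each of the two vanishing cycles of $E(2)$ occurs twelve times. So up to twelve copies of each, lying in distinct boundary fibres, bound disjoint thimbles, framed $-1$ relative to the product framing. Choose disjoint thimbles for the five circles
$$\alpha_+\times\theta_1,\qquad \beta_-\times\theta_2,\qquad \tau,\qquad q_\alpha\times S^1,\qquad q_\beta\times S^1,$$
where $q_\alpha$ and $q_\beta$ are the ends of the core of the $1$-handle. The last two thimbles and the product of this core with $S^1$ form a sphere of square $-2$. It misses $V\times S^1$ and the other thimbles, and it meets $D^*\times\theta_0$ transversely once.

We now use an observation of Gompf~\cite{Go3}. Attach a $2$-handle to the top of $I\times Y$, for a $3$-manifold $Y$, and delete a neighbourhood of its core extended vertically to the bottom. The result is the product of $I$ with the surgered manifold. Applying this to the first two thimbles gives an embedding of $H=I\times Q$ in $\Omega$. Here the framing $-1$ on the bottom face is the framing $+1$ in $\Sigma\times S^1$. This embedding agrees with that of $V\times S^1$ near $V\times\theta_0$ and near $\tau$. Adding neighbourhoods of the third thimble, of $D^*\times\theta_0$ and of the sphere gives an embedding of $C(G_1)$.

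Finally, take the symplectic sum with one more $E(2)$, along a regular fibre that misses the thimbles. The new summand contains a nucleus in the complement of its fibre~\cite{GM}. Now~(3) follows from Lemma~\ref{cable}.
\end{proof}

\section{Invariants of blocks}\label{inv}

We first state the facts that we need from the work of Ozsv\'ath and Szab\'o. We write $HF_{red}$ for the kernel of $HF^-\to HF^\infty$. It is the $U$-torsion submodule of $HF^-$, and is naturally isomorphic to the group $HF^+_{red}$ used in~\cite{Ga}. There is also a natural map $HF^-\to\HFh$, with kernel $U\cdot HF^-$.

\begin{enumerate}
\item[(a)] A $Spin^c$ cobordism $W$ induces maps $F_W$ on $HF^-$ and $\Fh_W$ on $\HFh$, and likewise on $HF^+$ and $HF^\infty$. They are defined up to sign, commute with $U$, the natural maps and the action of $H_1$, and satisfy the composition law. The map on $HF^\infty$ vanishes if $b_2^+(W)>0$~\cite{OS2}. It is an isomorphism if $W$ is a homology cobordism between homology spheres~\cite[Section~9]{OS3}.

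For $Z$ compact with connected boundary, let $y(Z)\in HF^-(\del Z)$ be the image of the generator of $HF^-(S^3)$ under $Z$ minus a ball. Let $\yh(Z)$ be its image in $\HFh(\del Z)$.

\item[(b)] There is a pairing $HF^-(Y)\otimes HF^-(Y')\to HF^-(Y\#Y')$ that commutes with cobordism maps~\cite[Section~4]{OS3}. So the boundary sum of $Y\times[0,1]$ with $Z$ sends $x$ to the product of $x$ and $y(Z)$. Further, $\widehat{CF}(Y\#Y')=\widehat{CF}(Y)\otimes\widehat{CF}(Y')$~\cite[Section~6]{OS1}, compatibly with handles attached to either summand. In particular $\HFh(Y)\otimes\HFh(Y')$ is a direct summand of $\HFh(Y\#Y')$.

\item[(c)] The top two non-zero degrees of $HF^-(T^3)$, in the torsion $Spin^c$ structure, are $H^2(T^3)$ and $H^1(T^3)$, and $H_1(T^3)$ acts by contraction. The top degree exceeds that of $HF^-(S^3)$ by $\frac12$~\cite[Proposition~1.9]{OS3}. For either orientation of $\del N=\pm\Sigma(2,3,11)$, we have $HF^-\cong\Z[U]\oplus\Z$~\cite[Section~8]{OS3}. If $H_1(Y)=\Z$, then $HF^\infty(Y)$, in the torsion $Spin^c$ structure, is $\Z$ in each degree in $\frac12+\Z$~\cite[Section~10]{OS1}.

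\item[(d)] A closed symplectic $4$-manifold with $b_2^+>1$ has mixed invariant $\pm1$ in its canonical $Spin^c$ structure~\cite{OS4}.
\end{enumerate}

On the boundary of a disc exterior $K$ we always use the torsion $Spin^c$ structure. If $K\subset\operatorname{int}Z$ and $H^2(Z)=H^3(Z)=0$, then $H^2(Z-\operatorname{int}K)\to H^2(\del K)$ is an isomorphism by Mayer--Vietoris. So our $Spin^c$ structure extends uniquely over $Z-\operatorname{int}K$, and the composition law for any decomposition of this cobordism has a single term. The same holds for any decomposition along a homology sphere. Maps on $\HFh$ also require a path between base points. We put the base point in $\del K$ away from $\tau$ and use vertical paths.

The $0$-framed and $(-1)$-framed handles along $\tau$ give maps
$$c:\HFh(\del K)\to\HFh(S^3)=\Z,\qquad t:\HFh(\del K)\to\HFh(\del K').$$
Let $L(K)=\ker c$. As $c(\yh(K))=\pm1$, we have
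\begin{equation}\label{split}
\HFh(\del K)=\Z\,\yh(K)\oplus L(K).
\end{equation}
By~\eqref{cap}, the maps $\Fh_{W(K,P)}$ preserve this splitting. Since $HF_{red}(S^3)=0$, the image of $HF_{red}(\del K)$ lies in $L(K)$.

By Lemma~\ref{H}(2), the cobordisms $W(K,H_k)$ all have the same ends. The next lemma compares them. It is an analogue of the torus surgery formula of Morgan, Mrowka and Szab\'o~\cite{MMS}.

\begin{lemma}\label{mult}
Let $K$ be a disc exterior and let $W_k=W(K,H_k)$. Then $F_{W_k}=\pm kF_{W_1}$ on $HF_{red}(\del K)$, and $\Fh_{W_k}=\pm k\Fh_{W_1}$ on $L(K)$.
\end{lemma}
\begin{proof}
Fill $T^3$ by $T^2\times D^2$ with meridian $\mu$. The degree shift is $\frac12$, so by~(c) the class $y(T^2\times D^2)$ lies in $H^2(T^3)$. It is annihilated by $\mu$, which is null-homologous in the filling. Hence it equals $\pm e\,PD(\mu)$ for an integer $e\geq0$. As $e$ is the divisibility of this class, it is a diffeomorphism invariant, and so does not depend on $\mu$.

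Decompose $W_k$ as the boundary sum of $\del K\times[0,1]$ with $T^2\times D^2$, followed by a cobordism starting at $\del K\#T^3$. The latter does not depend on $k$. Neither does its $Spin^c$ structure: this is torsion on $T^3$, so it extends over every filling, and on $W_k$ our structure is unique. Applying~(b) with $\mu=m+k\lambda$, we get
$$F_{W_k}=\pm(\Phi+k\Psi)$$
for homomorphisms $\Phi$ and $\Psi$ independent of $k$, and similarly on $\HFh$.

By Lemma~\ref{H}(1), $W_0$ contains a $0$-framed $2$-handle attached to $\del K\times[0,1]$ along $\tau$. So $\Phi=\pm F_{W_0}$ factors through $HF^-(S^3)$ and vanishes on $HF_{red}(\del K)$. Likewise $\Fh_{W_0}$ factors through $c$ and vanishes on $L(K)$.
\end{proof}

We next show that positive blocks lose nothing that is detected by $t$.

\begin{lemma}\label{prim}
If $P$ is positive then, for some $Spin^c$ structure on $B=B(P)$, there is a homomorphism $\psi:\HFh(\del B)\to\Z$ with $\psi(\yh(B))=1$.
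\end{lemma}
\begin{proof}
Let $B\sqcup N$ embed in the closed symplectic manifold $\Omega$, and use the canonical $Spin^c$ structure. Let $Z=\Omega-\operatorname{int}N$. Both $Z$ and $N$ have $b_2^+>0$, so $\del N$ is an admissible cut. The mixed invariant is the image of $y(Z)\in HF_{red}(\del Z)\cong\Z$ under a homomorphism. By~(d), $y(Z)$ generates this group. In the exact sequence
$$0\to HF^-(\del Z)/U\to\HFh(\del Z)\to\ker U\to0,$$
the left-hand group is $\Z^2$, with $y(Z)$ part of a basis, and the right-hand group is $\Z$. So some homomorphism to $\Z$ sends $\yh(Z)$ to $1$. Compose it with the map induced by $Z-\operatorname{int}B$.
\end{proof}

\begin{lemma}\label{transfer}
Let $K$ be a disc exterior and $P$ a positive block. There is a homomorphism $r:\HFh(\del(KP)')\to\HFh(\del K')$ with
$$r\circ t\circ\Fh_{W(K,P)}=t.$$
If $P=H_1$, then in addition $r\circ t\circ\Fh_{W(K,H_0)}=0$.
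\end{lemma}
\begin{proof}
Let $B=B(P)$. In $K'\natural B$, slide the $(-1)$-framed handle along $\tau\subset\del K$ over the $(+1)$-framed handle along $a$. It becomes a $0$-framed handle along a connected sum of $\tau$ and $a$. For the appropriate sign of the slide, the union of this handle with $K\natural P$ is $KP$. Hence $K'\natural B$ is obtained from $(KP)'$ by attaching one $2$-handle, compatibly with the inclusions of $K$.

Let $\Theta$ be the map induced by this last handle, for the $Spin^c$ structure given by Lemma~\ref{prim}. By~(b),
$$\Theta\,t\,\Fh_{W(K,P)}(x)=\pm\, t(x)\otimes\yh(B).$$
Define $r$ to be $\pm\Theta$, followed by a projection to $\HFh(\del K')\otimes\HFh(\del B)$ and then by $\mathrm{id}\otimes\psi$.

If $H_1$ is replaced by $H_0$, the same formula holds, with the same $\Theta$ and with $\yh(B(H_0))$ on the right. By Lemma~\ref{H}(1), $B(H_0)$ contains a sphere of square $1$, so it has a $\mathbb{CP}^2$ summand. Such a summand induces zero on $HF^\infty(S^3)$, hence on $HF^-(S^3)$. So $\yh(B(H_0))=0$ in every $Spin^c$ structure.
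\end{proof}

It remains to see how much $t$ detects. As in~\cite{EHL}, the tool is a surgery exact triangle.

\begin{lemma}\label{test}
Let $K$ be a disc exterior.
\begin{enumerate}
\item For every block $P$, the map $\Fh_{W(K,P)}$ vanishes on $\ker t$.
\item There is a homomorphism $\varepsilon:\HFh(\del K')\to\Z$ such that $\varepsilon t(\yh(K))=1$ and $\varepsilon t$ vanishes on the image of $HF_{red}(\del K)$.
\item If $\del K$ contains a torus meeting $\tau$ transversely once, then the natural map $HF_{red}(\del K)\to L(K)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the exact triangles for $S^3$, $\del K$ and $\del K'$~\cite[Section~9]{OS1}.

(1) The kernel of $t$ lies in the image of $\HFh(S^3)$ under the $0$-trace of the slice knot. This trace is the union of $S^2\times D^2$ and a homology cobordism from $S^1\times S^2$ to $\del K$. The class $\yh(S^2\times D^2)$ has degree $-\frac12$, so it is in the image of the action of $H_1(S^1\times S^2)$. Hence $\ker t\subset[\tau]\cdot\HFh(\del K)$. But $\tau$ is null-homologous in $W(K,P)$.

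(2) Let $\varepsilon$ be induced by $-K'$ minus a ball, viewed as a cobordism from $\del K'$ to $S^3$. The double of $K'$ is a homology sphere, so $\varepsilon t(\yh(K))=\pm1$ by~(a). The second assertion holds because $HF_{red}(S^3)=0$.

(3) By~(a), $y(K')$ generates $HF^\infty(\del K')$, so $HF^\infty(\del K)\to HF^\infty(\del K')$ is onto. The kernel of $HF^+(\del K)\to HF^+(\del K')$ comes from $HF^+(S^3)$, and hence from $HF^\infty(\del K)$. It follows that $HF_{red}(\del K)$ injects into $HF_{red}(\del K')$.

The slice knot has genus at most one. Let $C$ be its complex $CFK^\infty$. By the surgery formula~\cite{OS5}, $HF^+(\del K')$ is the homology of $C\{\max(i,j)\geq0\}$. This complex surjects onto $C\{i\geq0\}$, whose homology comes entirely from $H_*(C)$. So $HF^+_{red}(\del K')$ is a quotient of the homology of the kernel $C\{i<0,\,j\geq0\}$. Now $U$ maps this kernel into its subcomplex $C\{i\leq-2,\,j\geq0\}$. That subcomplex is acyclic, since $\widehat{HFK}$ vanishes in Alexander gradings at least $2$. Thus $U$ annihilates $HF_{red}(\del K')$, and so also $HF_{red}(\del K)$.

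Finally, suppose that $x\in HF_{red}(\del K)$ maps to zero in $\HFh$. Then $x=Uz$, where $z$ is again $U$-torsion. So $x=0$.
\end{proof}

\section{Exotic $\R^4$'s}

\subsection{Construction of $X_A$}
Every subgroup $A$ of $\Q$ is isomorphic to the limit of a system
$$\Z\xrightarrow{k_1}\Z\xrightarrow{k_2}\Z\longrightarrow\cdots$$
with integers $k_n\geq0$. Let $K_0$ be any disc exterior, for instance $S^1\times B^3$, and set
$$K_n=K_{n-1}H_{k_n}J,\qquad M_n=\del K_n.$$
The manifolds $M_n$ and their curves $\tau$ do not depend on the $k_n$. Let $X_A$ be the interior of $\bigcup K_n$. Removing thinner and thinner collars from the $K_n$ gives an exhaustion of $X_A$, which we also denote by $K_n$.

\begin{lemma}
This exhaustion is admissible, $X_A$ embeds in $\R^4$, and $X_A$ is homeomorphic to $\R^4$.
\end{lemma}
\begin{proof}
As $H^2(K_n,M_n)\cong H_2(K_n)=0$, the map $H^1(K_n)\to H^1(M_n)$ is onto. This gives admissibility. By~\eqref{cap}, the $K_n$ have compatible embeddings in $B^4$, so $X_A$ embeds in $\R^4$.

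The curve $\tau$ of each $H_{k_n}$ is identified with the curve $a$ of the following $J$. This is null-homotopic, as $\pi_1(J)=\Z$. So $\pi_1(H_{k_n})$ dies in $H_{k_n}J$, and hence so does the curve $\tau$ of $K_{n-1}$. The fundamental group of each piece, and of each $M_n$, is normally generated by its curve $\tau$. By van Kampen's theorem, $X_A$ and all the $X_A-\operatorname{int}K_n$ are simply connected. Also $H_i(X_A)=0$ for $i\geq2$. Thus $X_A$ is contractible and simply connected at infinity, and Freedman's theorem~\cite{Fr} applies.
\end{proof}

\subsection{Computation of End Floer homology}
First take every $k_n$ equal to $1$. Let $f_n$ and $\widehat f_n$ be the maps induced by the cobordism from $M_{n-1}$ to $M_n$, and set
$$E=\varinjlim\,(HF_{red}(M_n),f_n),\qquad \widehat E=\varinjlim\,(L(K_n),\widehat f_n).$$
Lemmas~\ref{J} and~\ref{test}(3) show that $HF_{red}(M_n)\subset L(K_n)$ for $n\geq1$. Hence $E\subset\widehat E$.

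\begin{lemma}\label{free}
Both $E/\Tors$ and $\widehat E/\Tors$ are isomorphic to $\Z^\infty$.
\end{lemma}
\begin{proof}
It suffices to show that $\widehat E/\Tors$ is free and that $E$ has infinite rank. Write $t_n$ and $\varepsilon_n$ for the maps $t$ and $\varepsilon$ of $K_n$. Applying Lemma~\ref{transfer} to $H_1$ and to $J$ gives homomorphisms $r_n$ with $r_nt_n\widehat f_n=t_{n-1}$. So each $t_n|_{L(K_n)}$ factors through a homomorphism
$$T_n:\widehat E\to\HFh(\del K_n'),$$
given on $L(K_j)$, $j>n$, by $r_{n+1}\cdots r_jt_j$.

Suppose $x\in L(K_n)$ and $T_n(x)$ has finite order. Then a non-zero multiple of $x$ lies in $\ker t_n$, so $x$ has finite order in $\widehat E$ by Lemma~\ref{test}(1). Now let $G\subset\widehat E/\Tors$ have finite rank. For some $n$, every element of $G$ has a non-zero multiple coming from $L(K_n)$. So $T_n$ embeds $G$ in the finitely generated free group $\HFh(\del K'_n)/\Tors$. A countable torsion-free abelian group whose finite rank subgroups are free is itself free, by Pontryagin's criterion~\cite[Section~19]{Fu}.

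For $n\geq1$, let $y_1,y_0\in HF^-(M_n)$ be the relative invariants of $K_{n-1}H_1J$ and $K_{n-1}H_0J$. They have the same degree, and by~\eqref{cap} both map to a generator of $HF^-(S^3)$. So both generate the group $HF^\infty(M_n)\cong\Z$ in that degree. For a suitable sign, therefore, $z_n=y_1\pm y_0$ lies in $HF_{red}(M_n)$. By the two assertions of Lemma~\ref{transfer},
$$T_{n-1}(z_n)=\pm\, t_{n-1}(\yh(K_{n-1})).$$
Lemma~\ref{test}(2) now shows that $\varepsilon_{n-1}T_{n-1}$ is $\pm1$ on $z_n$ and zero on $z_1,\dots,z_{n-1}$. So the $z_n$ are linearly independent in $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For general $k_n$, Lemma~\ref{mult} shows that the map from $HF_{red}(M_{n-1})$ to $HF_{red}(M_n)$ is $\pm k_nf_n$. The signs do not affect the limit. As tensor products commute with direct limits,
$$HE(X_A)\cong A\otimes E.$$
Since $A$ is flat, the quotient of this group by its torsion is $A\otimes(E/\Tors)\cong A^\infty$.

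With coefficients in a field $\F$, the proofs of Lemmas~\ref{mult}, \ref{transfer} and~\ref{test}(2) are unchanged. Here we use that $\yh(B)$ remains non-zero over $\F$, by Lemma~\ref{prim} and universal coefficients. So the limit $E_\F$ for $k_n=1$ has infinite dimension, by the last paragraph of the proof of Lemma~\ref{free}. Hence $HE(X_A;\F)\cong A\otimes E_\F\cong(A\otimes\F)^\infty$.
\end{proof}

\subsection{End sums}
Let $A_1,A_2,\dots$ be a finite or infinite sequence of subgroups of $\Q$, and let $K^i_n$ be the exhaustion of $X_{A_i}$. The end sum $X$ of the $X_{A_i}$ (see~\cite{Go1}) is homeomorphic to $\R^4$. It is exhausted by the boundary sums
$$Z_n=\natural_{i\leq n}K^i_n,$$
taken near the base points. This exhaustion is admissible, as $H_2(Z_n)=0$.

\begin{proof}[Proof of Theorem~\ref{sums}]
(1) The inclusions $K^i_n\subset Z_n$ induce maps $HE(X_{A_i})\to HE(X)$. Attaching the handle $h$ to every summand but the $j$-th embeds $Z_n$ in $K_n^j$. By~\eqref{cap} these embeddings are compatible as $n$ grows, so they induce maps $HE(X)\to HE(X_{A_j})$. The composite is $\pm1$ if $i=j$. It is zero if $i\neq j$, since $K_n^i$ is then sent into a ball. For the same reason, a class coming from $\del Z_n$ maps to zero when $j>n$. So $\bigoplus_iHE(X_{A_i})$ is a direct summand of $HE(X)$, and Theorem~\ref{main} gives the claim.\footnote{This argument applies equally to the end sum of a slice $\R^4$ and its mirror image, and so appears to conflict with the vanishing stated for such sums in~\cite[Theorem~1.4]{EHL}. No result of that preprint is used here.}

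(2) Let $\widehat{HE}(X)=\varinjlim\HFh(\del Z_n)$. The paths between base points are taken along a proper ray, which is unique up to isotopy in $X$~\cite{Go1}. The proof in~\cite{Ga} that $HE$ is independent of the admissible exhaustion uses only the composition law, so it applies to $\widehat{HE}$.

By~\eqref{split} and Lemmas~\ref{mult} and~\ref{free},
$$\widehat{HE}(X_A)/\Tors\cong\Z\oplus A^\infty,$$
where $\Z$ is generated by the classes $\yh(K_n)$. By~(b), $\HFh(\del Z_n)/\Tors$ is the tensor product of the corresponding groups for the summands. The maps are the tensor products of those for the summands, with each new factor inserted as $\yh$. Passing to the limit gives
$$\widehat{HE}(X)/\Tors\cong\Z\oplus\bigoplus_{\Gamma}\Big(\bigotimes_{i\in\Gamma}A_i\Big)^{\infty},$$
where $\Gamma$ runs over the non-empty finite sets of indices.

Choose continuum many infinite sets $\mathcal P$ of primes with pairwise finite intersections. Let $A(\mathcal P)$ be the group generated by the $1/p$ with $p\in\mathcal P$, and suppose that $A_i=A(\mathcal P_i)$. For $d\geq1$, there is a non-zero homomorphism $A(\mathcal P)^{\otimes d}\to\bigotimes_{i\in\Gamma}A_i$ if and only if all but finitely many $p\in\mathcal P$ lie in $\mathcal P_i$ for at least $d$ indices $i\in\Gamma$. This happens exactly when $\mathcal P_i=\mathcal P$ for at least $d$ indices $i\in\Gamma$. So the number of occurrences of $X_{A(\mathcal P)}$ is the supremum of those $d\geq0$ for which $A(\mathcal P)^{\otimes d}$ embeds in $\widehat{HE}(X)/\Tors$. This depends only on the oriented diffeomorphism type of $X$.
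\end{proof}

\end{document}
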